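\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ct}[1]{\mathbin{\square_{#1}}}
\newcommand{\br}[1]{\overline{#1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}

\title[On the existence of $v_2^{3^n}$]{On the existence of the self maps
$v_2^{3^n}$ on the generalized Moore spectra $S/(3,v_1^j)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
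We prove that $S/(3,v_1^j)$ has a self-map $v_2^{3^n}$ whenever
$2\le j\le 13\cdot 3^{n-3}-46$, and that this map is minimal if
$j\ge 12\cdot 3^{n-3}$. This determines the minimal period for infinitely
many $j$, and shows that it grows linearly in $j$. The maps realize the
elements $\beta_{s3^n/j}$ in the stable stems, for all $s\ge 1$ and all $j$
up to the same bound. We also prove an analogue at larger primes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

Write $V(0)$ for the mod $3$ Moore spectrum, and let $M(j)=S/(3,v_1^j)$ be
the cofiber of the $j$th iterate of the Adams map
$v_1:\Sigma^4V(0)\to V(0)$. By \cite{HS}, there is a $K(2)$-equivalence
$\Sigma^{16k}M(j)\to M(j)$ for some $k>0$. Let $k(j)$ be the least such $k$.

Behrens and Pemmaraju \cite{BP} constructed the minimal self-map $v_2^9$ on
$M(1)=V(1)$. Belmont and Shimomura \cite{BS} constructed $v_2^9$ on $M(j)$
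for $2\le j\le 8$, and remarked that a corrected form exists on $M(9)$. As
far as we know this is the best result to date at the prime $3$; see
\cite{Wan} for a recent application. Our main theorem treats arbitrarily
large $j$.

\begin{thm}\label{mainthm}
Let $n\ge 5$ and $2\le j\le 13\cdot 3^{n-3}-46$. Then there is a self-map
$$ v_2^{3^n}:\Sigma^{16\cdot 3^n}M(j)\to M(j) $$
inducing multiplication by $v_2^{3^n}$ on $BP$-homology. If moreover
$j\ge 12\cdot 3^{n-3}$, then this map is minimal: $k(j)=3^n$.
\end{thm}

The range in which the map is minimal is nonempty for every $n\ge 7$. For
example, $k(j)=3^7$ for $972\le j\le 1007$.

The strategy is to realize the Frobenius. If $\theta\in BP_*$ is invariant
modulo $(3,v_1^m)$ and $N$ is a power of $3$, then $\theta^N$ is invariant
modulo $(3,v_1^{mN})$. We show that the corresponding statement holds in
homotopy if one gives up a fraction of the exponent $mN$, and that this
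fraction does not grow with $N$.

\begin{thm}[{\bf Power Theorem}]\label{powerthm}
Let $m\ge 2$, let $d$ be even, and let $\theta\in BP_d$. Suppose that the
class of $\theta$ in $BP_*M(m)=BP_*/(3,v_1^m)$ is the Hurewicz image of an
element of $\pi_dM(m)$. If $q$ is a power of $3$ and
\begin{equation}\label{eq:range}
2\le j\le (2m-3)(q-3)-7,
\end{equation}
then the class of $\theta^{3q}$ in $BP_*M(j)$ is the Hurewicz image of an
element of $\pi_{3qd}M(j)$.
\end{thm}

Theorem~\ref{mainthm} comes from applying this to the class $v_2^9$ on
$M(8)$. The construction of that class in \cite{BS} uses a computer
calculation. No further machine computation is needed here.

To prove Theorem~\ref{powerthm}, we regard an element of $\pi_dM(m)$ as a
map $\Sigma^dM(m)^\vee\to S$ and apply the extended power $D_N$, where
$N=3q$. We then need a suitable class in the $M(j)$-homology of
$D_N(\Sigma^dM(m)^\vee)$. Section~\ref{sec:lines} establishes two vanishing
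lines. Section~\ref{sec:James} finds a mod $3$ homotopy class associated to
the James construction, and Section~\ref{sec:Anick} builds a comodule which
lets us pass from a sphere to a Moore spectrum. In Section~\ref{sec:power}
we show that the one remaining obstruction lies above a vanishing line.
Theorem~\ref{mainthm} is deduced in Section~\ref{sec:mainpf}, and larger
primes are treated in Section~\ref{sec:p}.

We record two consequences. The first determines $k(j)$ to within a factor
of $3$ for all large $j$.

\begin{cor}\label{cor:growth}
For all $j\ge 2$,
$$ \tfrac34(j+1)\le k(j)<\tfrac{81}{13}(j+46). $$
If $n\ge 6$ and $4\cdot 3^{n-2}\le j<4\cdot 3^{n-1}$, then $k(j)$ is one of
$3^n$, $2\cdot 3^n$ and $3^{n+1}$.
\end{cor}

\begin{proof}
The lower bound, and the divisibility of $k(j)$ by $3^n$ in the second
statement, come from Lemma~\ref{lem:lower}. For the upper bound, apply
Theorem~\ref{mainthm} with the least $n$ such that
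$13\cdot 3^{n-3}\ge j+46$. In the second statement
$j<12\cdot 3^{n-2}\le 13\cdot 3^{n-2}-46$, so $k(j)\le 3^{n+1}$.
\end{proof}

\begin{cor}\label{cor:betas}
Let $n\ge 5$, $s\ge 1$ and $1\le j\le 13\cdot 3^{n-3}-46$. Then
$\beta_{s3^n/j}$ survives the ANSS and detects an element of order $3$ in
$\pi_{16s3^n-4j-2}(S)$.
\end{cor}

\begin{proof}
Put $j'=13\cdot 3^{n-3}-46$ and form the composite
$$ S^{16s3^n}\to\Sigma^{16s3^n}M(j')\xrightarrow{(v_2^{3^n})^s}M(j')\to
M(j)\to\Sigma^{4j+1}V(0)\to S^{4j+2}. $$
It is killed by $3$, since the last map is. By the geometric boundary
theorem \cite[2.3.4]{Ravenel}, it is represented by the image of
$v_2^{s3^n}$ under the two connecting homomorphisms, which is
$\beta_{s3^n/j}$. This class is nonzero on the $2$-line
\cite[Theorem~2.6]{MRW}. It cannot be hit, because nonzero differentials
have length at least $5$.
\end{proof}

For $s$ prime to $3$, the algebraic elements $\beta_{s3^n/j}$ have
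$j<36\cdot 3^{n-3}$. Thus, for large $n$, more than a third of them are
realized. The corresponding range in \cite{BS} is $j\le 8$.

The closest earlier theorem valid for all $n$ is due to Oka \cite{Oka83} and
concerns primes $p\ge 5$. It realizes $\beta_{sp^n/j}$ for
$j\le 2^{n-1}(p-1)$, and for $j\le 2^{n-1}p$ if $s\ge 2$. The case $n=2$ was
improved by Shimomura \cite{Shimomura} and by Hong and Wang \cite{HW}.
Theorem~\ref{thm:p} below replaces the growth rate $2^n$ by $p^n$. A larger
range for $p\ge5$, reaching $j=p^n-1$, is asserted in \cite{Lin}. That
assertion includes the survival of every $h_0h_{n+1}$ in the Adams spectral
sequence. Later work such as \cite{HW} does not treat this as known, and
neither do we.

Several of our tools come from elsewhere. Building self-maps from $p$th
powers and vanishing lines is the method of Hopkins and Smith \cite{HS}.
Proposition~\ref{prop:James} is a stable form of the James--Hopf fibration
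used in the proof of the nilpotence theorem \cite{DHS}. The comodule in
Section~\ref{sec:Anick} is modeled on Anick's fibration \cite{Anick,GT},
although no unstable theorem is used. The idea of controlling multiplicative
obstructions in a category that records Adams filtration is taken from
Burklund \cite{Burklund}.

\begin{conventions}
Until Section~\ref{sec:p}, spectra are $3$-local, and $H$ and $H_*$ refer to
mod $3$ homology. Categories are $\infty$-categories. We write $X^\vee$ for
the dual of $X$, and $D_wX=(X^{\otimes w})_{h\Sigma_w}$ for the extended
power. ANSS stands for the Adams--Novikov spectral sequence, and $\Ext(X)$
for the $E_2$-term of the classical Adams spectral sequence of $X$.

We use Oka's theorem that $M(j)$ has a unital multiplication for $j\ge 2$
(\cite{Oka79}; see also \cite[\S2]{BS}). We also use the facts that
$\pi_{10}(S)$ is generated by $\beta_1$ and that $\beta_1^6=0$
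\cite[Appendix~A3]{Ravenel}.
\end{conventions}

\section{Two vanishing lines}\label{sec:lines}

In this section we lift $V(0)$ and $M(j)$ to a category which records Adams
filtration, and we bound the homotopy groups of the lifts. The category is
the construction of \cite{GIKR} with $H$ in place of $MU$; compare
\cite{Pst}.

For a spectrum $X$, define a filtered spectrum $\nu X$ by
$$ (\nu X)^n=\Tot\,\tau_{\ge n}(H^{\wedge\bullet+1}\wedge X). $$
The functor $\nu$ is lax symmetric monoidal. Let $\CC$ be the stable
symmetric monoidal category of $\nu S$-modules in filtered spectra. Let
$S^{t,s}$ be the free module on $S^t$ in filtration $t+s$, and put
$$ \Sigma^{t,s}W=S^{t,s}\otimes W,\qquad
\pi_{t,s}W=[S^{t,s},W]=\pi_t(W^{t+s}). $$
Thus $t$ is the stem and $s$ is the Adams filtration. We have
$\nu S^t=S^{t,0}$, while the categorical suspension is
$\Sigma=\Sigma^{1,-1}$. The following properties are read off from the
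definition.

\begin{enumerate}
\item The functor $\nu$ preserves cofiber sequences which are short exact in
homology. By induction on a minimal cell structure,
$\nu X\otimes\nu X'\simeq\nu(X\wedge X')$ for finite $X'$.
\item The colimit of the filtration is a colimit-preserving symmetric
monoidal functor $\re$ from $\CC$ to $S^\wedge_3$-modules, and
$\re\nu X=X^\wedge_3$ for finite $X$. The completion has no effect after
smashing with $M(j)$, so we suppress it.
\item If $X$ is finite and $\Ext^{s',t+s'}(X)=0$ for all $s'\ge s$, then
$\pi_{t,s}\nu X=0$. Indeed, the filtration is complete, and the homotopy
groups of its layers are the finite groups $\Ext^{*,*}(X)$.
\end{enumerate}

Put $\MM=\nu V(0)$. There is a cofiber sequence
$$ S^{0,0}\xrightarrow{\eta}\MM\to S^{1,0}. $$
Applying (1) to $V(0)\to V(1)\to\Sigma^5V(0)$ gives a lift
$v_1:\Sigma^{4,1}\MM\to\MM$ of the Adams map, with cofiber $\nu V(1)$. Let
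$\MM(j)$ be the cofiber of its $j$th iterate. Then $\re\MM(j)=M(j)$, and
$\MM(j)$ is an iterated extension of the objects $\Sigma^{4i,i}\nu V(1)$ for
$0\le i<j$.

For $\kappa>0$, we write $\ell_\kappa(W)\ge\rho$ to mean that $W$ lies in
the subcategory of $\CC$ generated under colimits and extensions by the
spheres $S^{t,s}$ with $t-\kappa s\ge\rho$. Such bounds add under tensor
product, and $\Sigma^{\pm1}$ changes them by $\pm(\kappa+1)$. In particular,
$\ell_\kappa(W)\ge\rho$ implies $\ell_\kappa(D_aW)\ge a\rho$.

\begin{lem}\label{lem:generic}
Suppose that $\pi_{t,s}Z=0$ for $t-\kappa s<\sigma$, and that
$\ell_\kappa(W)\ge\rho$. Then $\pi_{t,s}(Z\otimes W)=0$ for
$t-\kappa s<\sigma+\rho$.
\end{lem}

\begin{proof}
The objects $W$ satisfying the conclusion include the generating spheres.
They are closed under sums, extensions and suspension, and hence under
colimits.
\end{proof}

Recall that the May spectral sequence for the sphere \cite[3.2.5]{Ravenel}
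has $E_1$-term
$$ P[a_i:i\ge 0]\otimes E[h_{i,k}:i\ge1,k\ge0]\otimes
P[b_{i,k}:i\ge1,k\ge0]. $$
The generators have the following degrees.
\begin{center}
\begin{tabular}{c|c|c}
\hline
Generator & Stem $t$ & Filtration $s$\\
\hline\hline
$a_i$ & $2(3^i-1)$ & $1$\\
$h_{i,k}$ & $2(3^i-1)3^k-1$ & $1$\\
$b_{i,k}$ & $2(3^i-1)3^{k+1}-2$ & $2$\\
\hline
\end{tabular}
\end{center}

\begin{lem}\label{lem:line1}
We have $\pi_{t,s}\MM=0$ for $t-4s<-1$.
\end{lem}

\begin{proof}
Since $H_*V(0)=E[\tau_0]$, the May $E_1$-term for $V(0)$ is obtained by
omitting $a_0$. The only remaining generator with $t-4s<0$ is the exterior
class $h_{1,0}$, for which the value is $-1$. Now apply (3).
\end{proof}

\begin{prop}\label{prop:line2}
If $\ell_{16}(W)\ge\rho$ and $t-16s<\rho-12j-117$, then the map
$$ \re:\pi_{t,s}(\MM(j)\otimes W)\to\pi_t(M(j)\wedge\re W) $$
is zero.
\end{prop}

\begin{proof}
Let $B'\subset B$ be the $4$-skeleton and the $8$-skeleton of $BP$. Then
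$H_*(V(1)\wedge B)$ is the subcomodule
$E[\tau_0,\tau_1]\otimes\FF_3\{1,\xi_1,\xi_1^2\}$ of the dual Steenrod
algebra. Its May $E_1$-term is obtained by omitting $a_0$, $a_1$, $h_{1,0}$
and $b_{1,0}$. The only remaining generators with $t-16s<0$ are the exterior
classes $h_{1,1}$ and $h_{2,0}$, with values $-5$ and $-1$. Hence
$$ \pi_{t,s}(\nu V(1)\otimes\nu B)=0\qquad\text{for }t-16s<-6. $$

We now use the periodic resolution of the sphere by $B$, as in
\cite[Chapter~7]{Ravenel} and \cite[\S2]{BP}. The cofiber sequences
$B'\to B\to S^8$ and $S^0\to B\to\Sigma^4B'$ give maps
$$ S^{10,2}\to\Sigma^{3,1}\nu B'\to S^{0,0} $$
with cofibers $\Sigma^{3,1}\nu B$ and $\nu B$. Call the composite $b$, and
let $C(b^6)$ be the cofiber of its sixth power. Then $\MM(j)\otimes C(b^6)$
is an iterated extension of copies of $\nu V(1)\otimes\nu B$, shifted by
$$ i(4,1)+r(10,2)+\epsilon(3,1),\qquad
0\le i<j,\quad 0\le r\le5,\quad \epsilon\in\{0,1\}. $$
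Its homotopy therefore vanishes when
$$ t-16s<-6-12(j-1)-5\cdot 22-13=-12j-117. $$

By Lemma~\ref{lem:generic}, an element of $\pi_{t,s}(\MM(j)\otimes W)$ in
the stated range maps to zero in $\MM(j)\otimes C(b^6)\otimes W$. It is thus
divisible by $b^6$. Since $\re b$ is a multiple of $\beta_1$, we have
$\re(b^6)=0$.
\end{proof}

\section{The James construction as a coalgebra}\label{sec:James}

We work with graded objects $Z=(Z_w)_{w\ge0}$, either in spectra or in
$\CC$, under the convolution tensor product with unit $\one$. We call $w$
the \emph{weight}. A \emph{coalgebra} will mean a graded
$E_\infty$-coalgebra $C$ whose counit is an equivalence in weight $0$.

The cotensor product of two $C$-comodules is
$$ P\ct{C}Q=\Tot(P\otimes C^{\otimes\bullet}\otimes Q). $$
The layers of the $\Tot$ tower are
\begin{equation}\label{eq:layers}
P\otimes(\Sigma^{-1}C_{>0})^{\otimes h}\otimes Q,\qquad h\ge0,
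\end{equation}
so the limit is finite in each weight. It therefore commutes with tensor
products and with exact symmetric monoidal functors. In spectra it gives a
spectral sequence, finite in each weight,
\begin{equation}\label{eq:cotor}
\Cotor_{H_*C}(H_*P,H_*Q)\Rightarrow H_*(P\ct{C}Q).
\end{equation}

Because of this finiteness, cotensor products obey the duals of the usual
rules for relative tensor products \cite[\S\S4.4--4.5]{Lurie}. Formally, one
chooses a small stable symmetric monoidal subcategory $\mathcal E$
containing the objects in use, and regards coalgebras as graded commutative
algebras in $\mathrm{Ind}(\mathcal E^{\mathrm{op}})$. In particular,
cotensor products are associative and compute pullbacks of coalgebras, base
change of comodules is symmetric monoidal, and $C\otimes-$ is right adjoint
to the forgetful functor on comodules.

The truncation $Z_{\le w}\to Z$ of a coalgebra or comodule is a map of
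coalgebras or comodules. For a comodule $P$, the map $\one\ct{C}P\to P$ is
an equivalence in the lowest weight of $P$. It follows that a comodule
concentrated in a single weight is trivial.

For an ungraded object $Z$, let $\Sym Z=(D_wZ)_{w\ge 0}$ be the free
commutative algebra on $Z$ in weight $1$. The functor $\Sym$ is symmetric
monoidal from $\oplus$ to $\otimes$. Hence the diagonal of $Z$ makes
$\Sym Z$ a coalgebra, and the product of $\Sym Z$ makes it a monoid in
coalgebras.

\begin{lem}\label{lem:EM}
For maps $Z_1\to Z_0\leftarrow Z_2$, the natural map
$$ \Sym(Z_1\times_{Z_0}Z_2)\to\Sym Z_1\ct{\Sym Z_0}\Sym Z_2 $$
is an equivalence.
\end{lem}

\begin{proof}
The target is $\Tot\Sym(Z^\bullet)$, where
$Z^\bullet=Z_1\oplus Z_0^{\oplus\bullet}\oplus Z_2$. The normalization of
$Z^\bullet$ vanishes above degree $1$, and $\Tot Z^\bullet$ is the pullback.
So the normalization of $(Z^\bullet)^{\otimes w}$ vanishes above degree $w$,
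and its totalization is $(\Tot Z^\bullet)^{\otimes w}$. Totalizations of
this kind are preserved by every exact functor, and in particular by
$(-)_{h\Sigma_w}$.
\end{proof}

Fix an even integer $d$. In graded spectra, let $J$ be the free monoid in
coalgebras on the pointed coalgebra $\one\to(\Sym S^d)_{\le1}$. The
forgetful functor from $E_\infty$-coalgebras preserves colimits and tensor
products, so the underlying algebra of $J$ is the tensor algebra on $S^d$.
Thus
$$ J_w=S^{dw},\qquad H_*J=\FF_3[x],\quad\text{with $x$ primitive}. $$
By construction there is a coalgebra map $J\to\Sym S^d$. In weight $w$ it is
the inclusion of the bottom cell $S^{dw}\to D_wS^d$.

We will use the following calculation several times. If $z$ is primitive of
even degree, then $\FF_3[z]$ is the tensor product of the coalgebras
$\FF_3\{1,y,y^2\}$ for $y=z,z^3,z^9,\ldots$. Such a factor has
$$ \Cotor(\FF_3,\FF_3)=E\bigl[[y]\bigr]\otimes P\bigl[\langle y\rangle\bigr]. $$
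Here $[y]$ has cohomological degree $1$, total degree $|y|-1$, and the same
weight as $y$. The class $\langle y\rangle$ has cohomological degree $2$,
total degree $3|y|-2$, and three times the weight of $y$. If $y$ is
primitive of odd degree, then $E[y]$ has $\Cotor$ equal to
$P\bigl[[y]\bigr]$.

\begin{prop}\label{prop:James}
Let $q$ be a power of $3$, let $N=3q$, and let $J''$ be the comodule
$J/J_{\le q-1}$. There is a class
$$ \zeta\in\pi_{dN}\bigl(V(0)\wedge(\one\ct{J}J'')_N\bigr) $$
whose image in $V(0)\wedge J''_N=\Sigma^{dN}V(0)$ is the bottom cell.
\end{prop}

\begin{proof}
We have $H_*J=H_*J_{\le q-1}\otimes\FF_3[x^q]$ as coalgebras, and
correspondingly $H_*J''=H_*J_{\le q-1}\otimes(\FF_3[x^q]/\FF_3)$. Therefore
$$ \Cotor^h_{H_*J}(\FF_3,H_*J'')\cong
\Cotor^{h+1}_{\FF_3[x^q]}(\FF_3,\FF_3),\qquad h\ge 0. $$
In weight $3q$, the right side has basis $[x^{3q}]$ and
$\langle x^q\rangle$. These lie in $h=0$ and $h=1$, so the spectral sequence
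\eqref{eq:cotor} collapses in this weight.

Thus the finite spectrum $Z=(\one\ct{J}J'')_N$ has one homology class in
each of the degrees $dN$ and $dN-1$, and the first maps to $x^N$. It follows
that $Z\simeq S^{dN-1}\cup_a e^{dN}$ with $a\in3\ZZ_{(3)}$. The attaching
map becomes null after smashing with $V(0)$, and the top cell then gives
$\zeta$.
\end{proof}

To move these constructions into $\CC$, let $c$ be the colimit-preserving
symmetric monoidal functor from spectra to $\CC$, so that $cS^t=S^{t,-t}$.
For an integer $n$ and a graded spectrum $Z$, put
$$ (\iota_nZ)_w=\Sigma^{0,nw}cZ_w. $$
In other words, $\iota_n$ places weight $w$ in filtration $nw$ and then
extends scalars to $\nu S$. It is symmetric monoidal and preserves colimits,
so $\iota_n\Sym S^n=\Sym S^{n,0}$.

We write $J$ for $\iota_dJ$ as well. In $\CC$ we then have $J_w=S^{dw,0}$
and a coalgebra map $J\to\Sym S^{d,0}$. Since $\pi_{0,0}\MM=\ZZ/3$, the unit
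$\eta$ extends to a map $cV(0)\to\MM$. Proposition~\ref{prop:James}
therefore gives a class
\begin{equation}\label{eq:zeta}
\zeta\in\pi_{dN,0}\bigl(\MM\otimes(\one\ct{J}J'')_N\bigr)
\end{equation}
lifting $\eta\otimes1\in\pi_{dN,0}(\MM\otimes J_N)$.

\section{A stable form of Anick's fibration}\label{sec:Anick}

Put $Y=\Sigma^{d,0}\MM^\vee$, so that there is a cofiber sequence
$S^{d-1,0}\to Y\to S^{d,0}$. Define coalgebras in $\CC$ by
$$ E=J\ct{\Sym S^{d,0}}\Sym Y,\qquad C=\one\ct{J}E\simeq\Sym S^{d-1,0}. $$
The last equivalence is Lemma~\ref{lem:EM}. One may think of $E\to J$ as a
fibration with fiber $C$. In this section we cut the fiber down, mod $3$, to
one concentrated in weights at most $7$. We begin with the new fiber.

\begin{lem}\label{lem:F}
There is a map of $C$-comodules $F\to C$, which is an equivalence in weight
$0$, with the following properties.
\begin{enumerate}
\item[(a)] If $w=\epsilon+3i$ with $\epsilon\in\{0,1\}$ and $0\le i\le2$,
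then $F_w=S^{dw-\epsilon-2i,\,-i}$. For all other $w$ we have $F_w=0$.
\item[(b)] The graded object $G=\one\ct{C}(C/F)$ satisfies
$\ell_4(G_w)\ge dw+6$ for all $w$.
\end{enumerate}
\end{lem}

\begin{proof}
We make the construction in graded spectra, with $C=\Sym S^{d-1}$, and then
apply $\iota_{d-1}$. A cell of dimension $n$ and weight $w$ becomes the
sphere $S^{n,(d-1)w-n}$. For this sphere, $t-4s-dw$ equals
$$ \lambda=5(n-dw)+4w. $$

By \cite[IX.2.1]{BMMS}, the homology of $\Sym S^r$ is a free graded
commutative algebra. Its generators are the fundamental class and its
admissible iterates under the Dyer--Lashof operations
$z\mapsto\beta^\epsilon Q^az$ with $2a>|z|$. They are primitive, because the
operations are additive. Each operation triples the weight, and
$|\beta^\epsilon Q^az|\ge3|z|+1$.

In $H_*C$ we therefore have
$\lambda(\beta^\epsilon Q^az)\ge3\lambda(z)+5$. Let $e$ be the fundamental
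class, and let $f=\beta Q^{d/2}e$. The class $f$ has degree $3d-2$, and all
other generators of weight $3$ have higher degree. Hence
\begin{equation}\label{eq:lambda}
\lambda(e)=-1,\qquad\lambda(f)=2,\qquad
\lambda(z)\ge7\ \text{ for every other generator }z.
\end{equation}

Define $F=(\one\ct{J_{\le2}}\one)_{\le7}$. It maps, as a coalgebra, to
$\one\ct{\Sym S^d}\one\simeq C$. By \eqref{eq:cotor}, $H_*F$ has basis
$[x]^\epsilon\langle x\rangle^i$ with $\epsilon\le1$ and $i\le2$. This
proves (a).

We claim that $[x]^\epsilon\langle x\rangle^i$ maps to
$\pm e^\epsilon f^i$. Consider the spectral sequence \eqref{eq:cotor} for
$\one\ct{\Sym S^d}\one$ in weights at most $7$. Apart from $[x]$ and
$\langle x\rangle$, its generators have weight $3$ and total degree at least
$3d-1$. So $[x]^\epsilon\langle x\rangle^i$ spans the $E_2$-term in its
weight and total degree. The abutment contains the nonzero class
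$e^\epsilon f^i$ in that weight and degree. Thus
$[x]^\epsilon\langle x\rangle^i$ detects $\pm e^\epsilon f^i$, and the claim
follows by naturality.

Consequently $H_*F$ is the tensor factor $E[e]\otimes\FF_3\{1,f,f^2\}$ of
the coalgebra $H_*C$, and $\Cotor_{H_*C}(\FF_3,H_*F)$ is the tensor product
of the $\Cotor$ algebras of the remaining factors. By \eqref{eq:lambda},
each remaining factor is $E[y]$ or $\FF_3\{1,y,y^2\}$ with $\lambda(y)\ge6$.
The corresponding generators satisfy
$$ \lambda([y])=\lambda(y)-5\ge1,\qquad
\lambda(\langle y\rangle)=3\lambda(y)-10\ge1. $$
For $w>0$, the homology of $(\one\ct{C}F)_w$ is thus concentrated in degrees
with $\lambda\ge1$. This spectrum is bounded below and of finite type, so it
has a cell structure in those degrees. Finally, $G_0=0$ and
$G_w=\Sigma(\one\ct{C}F)_w$ for $w>0$. This proves (b).
\end{proof}

For an $E$-comodule $T$, write $\br T=\one\ct{J}T$. This is a $C$-comodule.
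The weight filtration of $J$ gives a filtration of $T=J\ct{J}T$ by the
objects $J_{\le r}\ct{J}T$. Its quotients are
\begin{equation}\label{eq:Jfilt}
(J_{\le r}\ct{J}T)/(J_{\le r-1}\ct{J}T)\simeq J_r\otimes\br T,
\end{equation}
where $J_r$ is placed in weight $r$.

\begin{prop}\label{prop:T}
For every $N$ there is a map of $E$-comodules $T\to E\otimes\MM$, which is
an equivalence in weight $0$, such that $\br T_w\simeq F_w\otimes\MM$ for
all $w\le N$.
\end{prop}

\begin{proof}
We construct a tower of $E$-comodules
$\cdots\to T^1\to T^0=E\otimes\MM$, together with cofiber sequences of
$C$-comodules
$$ F\otimes\MM\to\br{T^w}\to R^w. $$
These will satisfy
\begin{equation}\label{eq:induction}
R^w_u=0\ \text{ for }u\le w,\qquad
(\one\ct{C}R^w)_u\simeq G_u\otimes\MM\ \text{ for }u>w.
\end{equation}
We then take $T=T^N$. For $w=0$ we have $R^0=(C/F)\otimes\MM$, and
\eqref{eq:induction} holds.

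Suppose that $T^{w-1}$ has been constructed. Let $L$ be the weight $w$ part
of $R^{w-1}$, regarded as a graded object. By \eqref{eq:induction} it is
$G_w\otimes\MM$. We claim that the map
\begin{equation}\label{eq:extend}
(\br{T^{w-1}})_w\to L
\end{equation}
extends over $T^{w-1}_w$.

By \eqref{eq:Jfilt} and \eqref{eq:induction}, the cofiber of
$(\br{T^{w-1}})_w\to T^{w-1}_w$ is an iterated extension of the objects
$J_r\otimes F_{w-r}\otimes\MM$ for $1\le r\le w$. By Lemma~\ref{lem:F}(a),
it is a finite iterated extension of spheres with $t-4s\le dw+5$. Its
desuspension is then built from spheres with $t-4s\le dw$. On the other
hand, Lemmas~\ref{lem:generic}, \ref{lem:line1} and \ref{lem:F}(b) give
$$ \pi_{t,s}L=0\qquad\text{for }t-4s<dw+5. $$
Every map from the desuspended cofiber to $L$ is therefore null, which
proves the claim.

An extension of \eqref{eq:extend} is adjoint to a comodule map
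$T^{w-1}\to E\otimes L$. Let $T^w$ be its fiber; it agrees with $T^{w-1}$ in
weights less than $w$. Applying $\one\ct{J}-$ to the comodule map gives the
composite
$$ \br{T^{w-1}}\to R^{w-1}\to C\otimes L, $$
in which the second map is adjoint to the projection $R^{w-1}\to L$. Hence
$F\otimes\MM$ lifts to $\br{T^w}$, and the cofiber $R^w$ of the lift is the
fiber of $R^{w-1}\to C\otimes L$. This last map is an equivalence in weights
at most $w$. Moreover $\one\ct{C}(C\otimes L)=L$ is concentrated in weight
$w$. So \eqref{eq:induction} holds for $R^w$.
\end{proof}

\section{Proof of the Power Theorem}\label{sec:power}

Fix $m$, $d$, $q$ and $j$ as in Theorem~\ref{powerthm}, and put $N=3q$. Let
$\Sigma^dM(m)^\vee\to S^d$ be dual to the inclusion of the bottom cell. Most
of the work lies in the following proposition.

\begin{prop}\label{prop:omega}
There is a class
$$ \omega\in\pi_{dN}\bigl(M(j)\wedge D_N(\Sigma^dM(m)^\vee)\bigr) $$
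whose image in $M(j)\wedge D_NS^d$ is the inclusion of the bottom cell.
\end{prop}

Dualizing the cofiber sequence which defines $\MM(m)$ gives a fiber sequence
$$ X\to Y\to Y',\qquad X=\Sigma^{d,0}\MM(m)^\vee,\qquad
Y'=\Sigma^{-4m,-m}Y. $$
Through the maps $E\to\Sym Y\to\Sym Y'$, a comodule $P$ over $E$ or over
$\Sym Y$ becomes a comodule over $\Sym Y'$. Put
$$ \Phi(P)=\one\ct{\Sym Y'}P. $$
For an $E$-comodule $P$ there are natural maps
$\one\ct{E}P\to\Phi(P)\to P$. By Lemma~\ref{lem:EM}, the map
$\Phi(\Sym Y)\to\Sym Y$ is identified with $\Sym X\to\Sym Y$.

Take $T$ as in Proposition~\ref{prop:T}. For a $J$-comodule $Z$, the object
$Z\ct{J}T=(Z\ct{J}E)\ct{E}T$ is an $E$-comodule. We obtain a cofiber
sequence of $E$-comodules
\begin{equation}\label{eq:KTQ}
K\to T\to Q,\qquad K=J_{\le q-1}\ct{J}T,\qquad Q=J''\ct{J}T.
\end{equation}
The composite $T\to E\otimes\MM\to J\otimes\MM$ induces a map
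$Q\to J''\otimes\MM$. Note that $J''_N=J_N$.

\begin{lem}\label{lem:xi}
There is a class $\xi\in\pi_{dN,0}(\MM\otimes\Phi(Q)_N)$ whose image in
$\MM\otimes J_N\otimes\MM$ is $\eta\otimes1\otimes\eta$.
\end{lem}

\begin{proof}
Base change along $\one\to E$ is symmetric monoidal, so
$$ \one\ct{E}Q\simeq(\one\ct{J}J'')\otimes(\one\ct{E}T). $$
This equivalence is natural in $T$. By comparison with $E\otimes\MM$, the
map from the left side to $J''\otimes\MM$ is the tensor product of
$\one\ct{J}J''\to J''$ and $\one\ct{E}T\to\MM$. The second of these is an
equivalence in weight $0$. With $\zeta$ as in \eqref{eq:zeta}, we may
therefore take $\xi$ to be the image of $\zeta\otimes\eta$ under
$\one\ct{E}Q\to\Phi(Q)$.
\end{proof}

\begin{lem}\label{lem:estimate}
We have $\ell_{16}(\Phi(K)_N)\ge dN+12(2m-3)(q-3)+27$.
\end{lem}

\begin{proof}
Put $A=12m-18$, so that $A\ge 6$. The cells of $Y'$ are $S^{d-1-4m,-m}$ and
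$S^{d-4m,-m}$. Hence for $a\ge1$,
$$ \ell_{16}(\Sigma^{-1}D_aY')\ge a(d+12m-1)-17\ge a(d+A). $$
By \eqref{eq:layers}, $\Phi(K)_N$ is a finite iterated extension of objects
$$ \Sigma^{-1}D_{a_1}Y'\otimes\cdots\otimes\Sigma^{-1}D_{a_h}Y'\otimes K_w $$
with $a_1,\ldots,a_h\ge1$ and $a_1+\cdots+a_h=N-w$.

By \eqref{eq:Jfilt} and Proposition~\ref{prop:T}, each $K_w$ with $w\le N$
is an iterated extension of objects $J_r\otimes F_{\epsilon+3i}\otimes\MM$,
where
$$ w=r+\epsilon+3i,\qquad r\le q-1,\qquad\epsilon\le1,\qquad i\le2. $$
By Lemma~\ref{lem:F}(a), such an object has
$\ell_{16}\ge dw-\epsilon+14i$. Every piece of $\Phi(K)_N$ thus satisfies
$$ \ell_{16}\ge dN+(N-r-\epsilon-3i)A-\epsilon+14i. $$
Since $A\ge6$, the right side decreases in each of $r$, $\epsilon$ and $i$.
Its minimum, at $(r,\epsilon,i)=(q-1,1,2)$, is $dN+(2q-6)A+27$. This is the
stated bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:omega}]
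Push $\xi$ forward along $\MM\to\MM(j)$. Its boundary for the sequence
\eqref{eq:KTQ} lies in
$$ \pi_{dN-1,1}(\MM(j)\otimes\Phi(K)_N), $$
where $t-16s=dN-17$. By Lemma~\ref{lem:estimate} and
Proposition~\ref{prop:line2}, the boundary has zero realization provided
that
$$ -17<12(2m-3)(q-3)+27-12j-117. $$
This says that $12j<12(2m-3)(q-3)-73$, which follows from \eqref{eq:range}.
So $\re\xi$ lifts to a class
$$ \xi'\in\pi_{dN}(M(j)\wedge\re\Phi(T)_N). $$

By Lemma~\ref{lem:xi}, the map $\Phi(T)\to E\otimes\MM\to J\otimes\MM$ takes
$\xi'$ to the bottom cell of $M(j)\wedge S^{dN}\wedge V(0)$. By the
definition of $E$, the two composites
\begin{gather*}
\Phi(T)\to J\otimes\MM\to\Sym S^{d,0}\otimes\MM,\\
\Phi(T)\to\Phi(\Sym Y)\otimes\MM=\Sym X\otimes\MM\to\Sym S^{d,0}\otimes\MM
\end{gather*}
agree. Thus the image of $\xi'$ in
$M(j)\wedge D_N(\Sigma^dM(m)^\vee)\wedge V(0)$ lifts the bottom cell of
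$M(j)\wedge D_NS^d\wedge V(0)$. We obtain $\omega$ by applying the unital
pairing
$$ M(j)\wedge V(0)\to M(j)\wedge M(j)\to M(j) $$
to the two outer factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{powerthm}]
Regard the given element of $\pi_dM(m)$ as a map
$v:\Sigma^dM(m)^\vee\to S$. Let $v'\in\pi_{dN}M(j)$ be the image of $\omega$
under
$$ D_N(\Sigma^dM(m)^\vee)\xrightarrow{D_Nv}D_NS\to S. $$

We compute its Hurewicz image using the $E_\infty$-ring $MU$. The map
$MU_d\to MU_dM(m)$ is onto, so the composite of $v$ with the unit of $MU$
factors as
$$ \Sigma^dM(m)^\vee\to S^d\xrightarrow{u}MU $$
for some $u\in MU_d$. The unit is an $E_\infty$-map. Therefore the
$MU$-Hurewicz image of $v'$ is the image of $\omega$ under
$$ D_N(\Sigma^dM(m)^\vee)\to D_NS^d\xrightarrow{D_Nu}D_NMU\to MU. $$
By Proposition~\ref{prop:omega}, this is the class of $u^N$.

The ring map $MU\to BP$ sends $u$ to an element congruent to $\theta$ modulo
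$(3,v_1^m)$. Since $N$ is a power of $3$, it sends $u^N$ to an element
congruent to $\theta^N$ modulo $(3,v_1^{mN})$. As $j\le mN$, the
$BP$-Hurewicz image of $v'$ is the class of $\theta^N$.
\end{proof}

\section{Proof that $v_2^{3^n}$ extends over $M(j)$ and is minimal}
\label{sec:mainpf}

Minimality will follow from a known algebraic constraint, which we extract
from the work of Miller, Ravenel and Wilson.

\begin{lem}\label{lem:lower}
Let $j\ge2$ and $k>0$, and let $g:\Sigma^{16k}M(j)\to M(j)$ be a
$K(2)$-equivalence. If $3^i$ is the largest power of $3$ dividing $k$, then
$i\ge1$ and $j<4\cdot3^{i-1}$.
\end{lem}

\begin{proof}
On $BP$-homology, $g$ is multiplication by a primitive
$\theta\in BP_*/(3,v_1^j)$. The primitives of $BP_*/(3,v_1)$ form the ring
$\FF_3[v_2]$, so $\theta\equiv\gamma v_2^k$ modulo $v_1$ for some
$\gamma\in\FF_3$. If $\gamma$ were zero, the telescope of $g$ would be
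$BP$-acyclic, and hence $K(2)$-acyclic. So $\gamma\ne0$.

The element $\theta/v_1^j$ now shows that $v_2^k/v_1$ is divisible by
$v_1^{j-1}$ in the $\FF_3[v_1]$-module of primitives of
$v_2^{-1}BP_*/(3,v_1^\infty)$. By \cite[Theorem~5.3]{MRW}, the element
$v_2^k/v_1$ spans the socle of a cyclic direct summand of this module. The
summand has length $1$ if $i=0$, and length $3^i+3^{i-1}-1$ if $i\ge1$.
Hence $j$ is at most this length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Belmont and Shimomura \cite[\S4]{BS} prove that $v_2^9$ is a permanent cycle
in the ANSS for $M(8)$. Apply Theorem~\ref{powerthm} with $m=8$,
$\theta=v_2^9$ and $q=3^{n-3}$. The upper bound in \eqref{eq:range} becomes
$13q-46$, and we obtain a class $v'\in\pi_{16\cdot3^n}M(j)$ with Hurewicz
image $v_2^{3^n}$. The composite
$$ \Sigma^{16\cdot3^n}M(j)\xrightarrow{v'\wedge1}M(j)\wedge M(j)\to M(j) $$
restricts to $v'$ on the bottom cell. It therefore induces multiplication by
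$v_2^{3^n}$ on the cyclic $BP_*$-module $BP_*M(j)$. In particular it is a
$v_2^{-1}BP$-equivalence, and so a $K(2)$-equivalence.

If $j\ge12\cdot3^{n-3}=4\cdot3^{n-2}$, then $3^n$ divides $k(j)$ by
Lemma~\ref{lem:lower}. Hence $k(j)=3^n$.
\end{proof}

\section{Primes greater than $3$}\label{sec:p}

In this section $p\ge5$, spectra are $p$-local, and $M(j)=S/(p,v_1^j)$. We
use two results of Oka: every $M(j)$ is a ring spectrum \cite{Oka79}, and
$M(p-1)$ has a self-map inducing $v_2^p$ on $BP$-homology \cite{Oka75}.

\begin{thm}\label{thm:p}
There is a constant $c_p$ with the following property. Let $m\ge2$, let $d$
be even, and suppose that the class of $\theta\in BP_d$ is in the Hurewicz
image for $M(m)$. If $q$ is a power of $p$ and
$$ 1\le j\le\bigl((p-1)m-p\bigr)q-c_p, $$
then the class of $\theta^{pq}$ is in the Hurewicz image for $M(j)$. In
particular, for $n\ge 2$, the spectrum $M(j)$ has a self-map $v_2^{p^n}$
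whenever
$$ 1\le j\le(p^2-3p+1)p^{n-2}-c_p. $$
\end{thm}

\begin{proof}
We repeat Sections~\ref{sec:lines}--\ref{sec:power} with $N=pq$, and with
$\kappa_1=2p-2$ and $\kappa_2=2p^2-2$ in place of $4$ and $16$. The changes
are as follows.

\emph{Vanishing lines.} The proof of Lemma~\ref{lem:line1} gives
$\pi_{t,s}\MM=0$ for $t-\kappa_1s<-1$. In Proposition~\ref{prop:line2}, take
$B'$ and $B$ to be the skeleta of $BP$ of dimensions $(p-2)\kappa_1$ and
$(p-1)\kappa_1$. Again $h_{1,1}$ and $h_{2,0}$ are the only May generators
for $V(1)\wedge B$ with $t-\kappa_2s<0$. The element
$\re b\in\pi_{p\kappa_1-2}(S)$ is nilpotent \cite{Nishida}. So the
proposition holds for $t-\kappa_2s<\rho-2p(p-1)j-c'$, where $c'$ depends
only on $p$.

\emph{The James construction.} The factors $\FF_3\{1,y,y^2\}$ become
$\FF_p\{1,\ldots,y^{p-1}\}$. The class $\langle y\rangle$ has total degree
$p|y|-2$ and $p$ times the weight of $y$. The proof of
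Proposition~\ref{prop:James} is otherwise unchanged.

\emph{The fiber.} Here we may take $F=C_{\le1}$, whose homology is $E[e]$.
The function $\lambda$ is now $(2p-1)(n-dw)+(2p-2)w$, and $\lambda(e)=-1$.
Since $|\beta^\epsilon Q^az|\ge p|z|+p-2$, we have
$$ \lambda(\beta^\epsilon Q^az)\ge p\lambda(z)+(p-2)(2p-1). $$
For $p\ge5$ this shows that every generator other than $e$, and hence each
of its positive powers, has $\lambda\ge2p$. The corresponding classes $[y]$
and $\langle y\rangle$ have $\lambda\ge1$, so
$\ell_{\kappa_1}(G_w)\ge dw+2p$. The obstructions in
Proposition~\ref{prop:T} are again carried by spheres with
$t-\kappa_1s\le dw$, and therefore vanish.

\emph{The final estimate.} In Lemma~\ref{lem:estimate}, the number $A$
becomes
$$ (\kappa_2-\kappa_1)m-\kappa_2-2=2p\bigl((p-1)m-p\bigr)>0. $$
We have $K_w=0$ for $q<w\le N$, and $\ell_{\kappa_2}(K_w)\ge dw-1$ for
$w\le q$. Thus $\ell_{\kappa_2}(\Phi(K)_N)\ge dN+(p-1)qA-1$. The boundary of
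$\xi$ has zero realization provided that
$$ -1-\kappa_2<(p-1)qA-1-2p(p-1)j-c'. $$
Dividing by $2p(p-1)$ gives the first assertion.

For the second assertion, take $m=p-1$, $\theta=v_2^p$ and $q=p^{n-2}$, and
extend over $M(j)$ as in Section~\ref{sec:mainpf}.
\end{proof}

\end{document}
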